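\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\by}{\mathbf y}\newcommand{\bc}{\mathbf c}\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sd}{\mathsf d}\newcommand{\se}{\mathsf e}\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}\newcommand{\sw}{\mathsf w}
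\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\tchi}{\tilde\chi}

\begin{document}
\title[Pure multi-solitons with free scales]{Classification of pure multi-solitons with free scales for the 5D energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions of
\[
\partial_t^2u-\Delta u=|u|^{\frac43}u,\qquad (t,x)\in[T_0,\infty)\times\R^5,
\]
that approach in the energy space a sum of $K$ ground states with distinct velocities and time-dependent scales and centers. We assume no rate of convergence, no collinearity, and no convergence of the parameters.

When the solitons have the same sign, the classification is complete. The scales converge to a nonzero vector of $[0,\infty)^K$ and the centers approach straight lines. A scale with limit zero is equivalent to an explicit multiple of $t^{-2}$. Every choice of limits is attained, by exactly a $K$-parameter family. For arbitrary signs, the same holds if the scales are $o(t/\log t)$ and each concentrating soliton satisfies a sign condition.
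\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
This article concerns the focusing energy-critical wave equation in five space dimensions,
\begin{equation}\label{wave}
\partial_t^2u-\Delta u=|u|^{\frac43}u .
\end{equation}
Solutions are understood in the usual sense \cite{KM}: $\vec u=(u,\partial_tu)$ is continuous in $\cE=\dot H^1\times L^2$, and $u$ belongs to $\cS=L_t^{7/3}L_x^{14/3}$ locally in time. The ground state $W(x)=(1+|x|^2/15)^{-3/2}$ generates the traveling waves $W_\ell(x-\ell t)$, where $|\ell|<1$ and $W_\ell(x)=W((1-\ell\otimes\ell)^{-1/2}x)$. For $p=(\lambda,\by)\in(0,\infty)\times\R^5$, put
\[
W_{\ell,p}(x)=\lambda^{-\frac32}W_\ell\Big(\frac{x-\by}\lambda\Big),\qquad \vec W_{\ell,p}=(W_{\ell,p},-\ell\cdot\nabla W_{\ell,p}).
\]
We fix $K\ge2$, signs $\epsilon_k=\pm1$ and distinct velocities $\ell_1,\dots,\ell_K$ in the open unit ball. Two solutions that agree for large $t$ are identified.

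Martel and Merle constructed multi-solitons with prescribed constant scales, first for collinear velocities \cite{MM1,MM2} and then in general \cite{MM3}. They also obtained the following classification.

\begin{theorem}[\cite{MM4}]\label{th0}
Let the $\ell_k$ be collinear, $\lambda_k^\infty>0$ and $\by_k^\infty\in\R^5$. The solutions of \eqref{wave} such that, for some $\delta>0$,
\[
\Big\|\vec u(t)-\sum_k\epsilon_k\vec W_{\ell_k,(\lambda_k^\infty,\,\ell_kt+\by_k^\infty)}\Big\|_\cE\lesssim t^{-\frac12-\delta}
\]
form a $K$-parameter family.
\end{theorem}

In the soliton resolution problem \cite{DJKM}, the scales and the centers depend on time and are not known to converge. The natural class to classify is therefore the following larger one.

\begin{definition}\label{def}
A solution of \eqref{wave} on $[T_0,\infty)$ is a \emph{pure multi-soliton} if there are functions $p_k=(\lambda_k,\by_k)$ such that, as $t\to+\infty$,
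\begin{equation}\label{pure}
N(t):=\Big\|\vec u(t)-\sum_k\epsilon_k\vec W_{\ell_k,p_k(t)}\Big\|_\cE\to0,\qquad \frac{\lambda_k(t)}t\to0,\qquad\frac{\by_k(t)}t\to\ell_k .
\end{equation}
It has \emph{asymptotic parameters} $(\lambda^\infty,\by^\infty)\in[0,\infty)^K\times\R^{5K}$ if moreover $\lambda_k(t)\to\lambda_k^\infty$ and $\by_k(t)-\ell_kt\to\by_k^\infty$.
\end{definition}

The value $\lambda_k^\infty=0$ is allowed. Let $\cI=\{k:\lambda_k^\infty>0\}$, $\cJ=\{k:\lambda_k^\infty=0\}$, and
\begin{gather*}
\Phi_k=15^{\frac32}\epsilon_k\sum_{m\ne k}\frac{\epsilon_m(\lambda_m^\infty)^{3/2}}{\sigma_{k,m}^3},\qquad
\sigma_{k,m}=\Big(\frac{(1-\ell_k\cdot\ell_m)^2}{(1-|\ell_k|^2)(1-|\ell_m|^2)}-1\Big)^{\frac12},\\
\kappa=\frac{3\int W^{7/3}}{2\|\frac32W+x\cdot\nabla W\|_{L^2}^2}.
\end{gather*}
The parameters are called \emph{admissible} if $\Phi_k>0$ for all $k\in\cJ$. This is no restriction when $\cJ=\emptyset$. When all the signs are equal, it only means that $\lambda^\infty\ne0$.

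\begin{theorem}[Multi-existence]\label{th1}
For any admissible $(\lambda^\infty,\by^\infty)$, there is a family $\{S_\bA\}_{\bA\in\R^K}$ of distinct pure multi-solitons with these asymptotic parameters. They satisfy $N(t)\lesssim t^{-2}$ and
\[
\lim_{t\to\infty}t^2\lambda_k(t)=\frac{(\kappa\Phi_k)^2}{36(1-|\ell_k|^2)}\qquad(k\in\cJ).
\]
For $\bA$ in a bounded set, they are defined on a common half-line and depend continuously on $\bA$. The difference of any two of them decays exponentially in $\cE$.
\end{theorem}

\begin{theorem}[Classification]\label{th2}
Let $u$ be a pure multi-soliton. Assume that all the signs $\epsilon_k$ are equal, or that $\max_k\lambda_k(t)=o(t/\log t)$. Then:
\begin{enumerate}
\item $u$ has asymptotic parameters, and $\lambda^\infty\ne0$;
\item if they are admissible, then $u=S_\bA$ for a unique $\bA\in\R^K$.
\end{enumerate}
In particular, for equal signs, Theorem \ref{th1} lists all the pure multi-solitons.
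\end{theorem}

\begin{remark}
For constant scales, Theorem \ref{th2} removes both the decay rate and the collinearity from Theorem \ref{th0}, for any signs. The first of these is posed as an open question in \cite{MM4}. The main points here are that the convergence of the parameters is a conclusion, and that the list has to be enlarged by the solutions with $\cJ\neq\emptyset$.
\end{remark}

\begin{remark}
For mixed signs, two cases are left open: scales that are not $o(t/\log t)$, and limits with $\Phi_k\le0$ for some $k\in\cJ$. We expect the first restriction to be necessary. Indeed, the model equation $\ddot\lambda=-c\lambda^2t^{-3}$ for two opposite solitons has solutions $\lambda\sim t/(c\log t)$. We do not prove that \eqref{wave} has such solutions.
\end{remark}

\begin{remark}
Families parametrized by the exponential directions appear in \cite{DM,Co}, and unconditional classifications are known for the generalized KdV and Klein--Gordon equations \cite{Co,CJ}. The rate $t^{-2}$ was found by Jendrej and Martel \cite{JM} for bubbles that all concentrate, at fixed points. See \cite{JZZ} for the rigidity of that regime under comparability of the scales, and \cite{Zh} for radial pure multi-bubbles.

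Several of our tools are adapted from earlier work. Splitting a wave into one component for each moving center is customary for charge transfer models \cite{RSS}. Norms along timelike lines are used in \cite{BG}. The monotonicity formula is a variant of those in \cite{KM,DJKM}. The effect of a regular background on a bubble is studied in \cite{Je}, and the use of a virial identity as a convexity property of the scale follows \cite{JL}.
\end{remark}

\subsection{Organisation of the article}
Section \ref{S2} collects facts on one soliton and on the advanced propagator. A pure multi-soliton is the advanced potential of its own nonlinearity. Cutting this source into cones splits the solution into components, each of which is one soliton in a weak external field.

Section \ref{S3} proves the convergence of the parameters. The equality of the signs enters through the positivity of a kernel.

Section \ref{S4} gives a linear estimate around a slowly modulated soliton. In Section \ref{S5} it is used in a contraction argument, which proves Theorem \ref{th1}.

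Section \ref{S6} shows that every pure multi-soliton with admissible parameters is one of the fixed points. Most of the work there is to exclude concentration faster than $t^{-2}$.

\section{Preliminaries}\label{S2}
\subsection{Notation}
We write $\Box=\partial_t^2-\Delta$, $f(u)=|u|^{4/3}u$, $\partial=\nabla_{t,x}$, and $\langle\cdot,\cdot\rangle$ for the product of $L^2(\R^5)$. The original coordinates are called frame $0$. Frame $k$ is the Lorentz system $(t_k,x_k)$, with the same origin, in which the velocity $\ell_k$ becomes $0$. With $\chi$ a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, set
\[
\cC_k(a)=\{|x_k|\le ac_*t_k\},\quad \chi_k^a=\chi\Big(\frac{|x_k|}{ac_*t_k}\Big),\quad\chi_k=\chi_k^1,\quad\tchi_k=\chi_k^{1/4},\quad\chi_0=1-\sum_{k\geq1}\chi_k ,
\]
where $\chi_k^a=0$ for $t_k\le0$. The constant $c_*$ is small in terms of the velocities. In particular, the cones $\cC_k(16)$ meet only at the origin and lie in $\{|x|\le r_0t\}$ for some $r_0<1$.

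The energy of a free wave controls its energy and its $\cS$ norm in each frame. By Duhamel's formula, the same is true with a source that lies in $L^1L^2$ in any one frame. By the small data theory, a solution of \eqref{wave} with small energy in a ball, or outside a ball, obeys the linear estimates in the domain of dependence. These include the bound on the flux of $|\partial_{\rm tan}u|^2+u^2/|x|^2$ through $\{|x|=t\}$.

Let $W_p=W_{0,p}$, $V=f'(W_p)$ and $Z=\partial_pW_p$. The six components of $Z$ span the kernel of $-\Delta-V$ in $\dot H^1$. There is one negative eigenvalue $-\nu^2/\lambda^2$, with exponentially decaying normalized eigenfunction $Y_p$, and the operator is coercive modulo these seven directions \cite{DM,MM1}. The Gram matrix $\Gamma=\langle Z,Z\rangle$ is diagonal and independent of $p$. Differentiating it in $p$ gives
\begin{equation}\label{flat}
\langle\partial_p^2W_p,Z\rangle=0.
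\end{equation}

\subsection{One soliton with a source}
Given $\ell$, choose $\cZ\in C_c^\infty(\R^5;\R^6)$ such that $\langle\cZ,\partial_pW_{\ell,p}\rangle$ is invertible at $p=(1,0)$. Let $\cZ_p=\lambda^{-5/2}\cZ((x-\by)/\lambda)$.

\begin{lemma}\label{one}
Let $\Box v=f(v)+G$, with $G\in L^1_{\rm loc}L^2$ and $\vec v(t)$ close to the family $\{\vec W_{\ell,p}\}_p$. There is a $C^1$ path $p$ such that $\langle v-W_{\ell,p},\cZ_p\rangle=0$ and $n=\|\vec v-\vec W_{\ell,p}\|_\cE$ is comparable to the distance to the family. Let $\sE$ be the difference between the values at $\vec v$ and at $\vec W_{\ell,p}$ of
\[
\int\tfrac12|\partial v|^2+\partial_tv\,\ell\cdot\nabla v-\tfrac3{10}|v|^{\frac{10}3}.
\]
There are functions $a^\pm=O(n)$ such that, with $\nu_\ell=\nu\sqrt{1-|\ell|^2}$,
\begin{gather}
|\dot\lambda|+|\dot\by-\ell|\lesssim n,\qquad|\sE|\lesssim n^2,\qquad cn^2\le\sE+C(a^+)^2+C(a^-)^2,\label{one1}\\
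\dot\sE=\int G(\partial_t+\ell\cdot\nabla)v=O(n\|G\|_{L^2}),\qquad\Big|\dot a^\pm\mp\frac{\nu_\ell}\lambda a^\pm\Big|\lesssim\frac{n^2}\lambda+\|G\|_{L^2}.\label{one2}
\end{gather}
For $\ell=0$ and $g=v-W_p$, one has $a^\pm=\langle\partial_tg\pm\nu g/\lambda,Y_p\rangle$.
\end{lemma}
This is the usual modulation lemma. It rests on the coercivity of the Hessian of $\sE$ modulo its kernel and the two exponential directions; see \cite{MM1} or \cite[Section 2.3]{MM4}. The choice of $\cZ$ is immaterial, since $a^\pm$ vanish on the kernel.

We shall integrate \eqref{one2} in two ways. If $n+\lambda/t\le\eta$ on $[t/2,2t]$, then
\begin{equation}\label{one3}
|a^\pm(t)|\lesssim\eta\sup_{[t/2,2t]}n+\|G\|_{L^1L^2([t/2,2t])}.
\end{equation}
If $n+\lambda/t\to0$ at infinity, then
\begin{equation}\label{one4}
\sup_{[t,\infty)}n\lesssim|a^-(t)|+\|G\|_{L^1L^2([t,\infty))}.
\end{equation}

\begin{lemma}[Change of frame]\label{frame}
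Let $\Box v=\chi_kf(v)+G$ with $G$ supported in $\cC_k(2)$. Suppose that, at time $t$ of one frame, $\vec v$ is at distance $n$ from a traveling wave $Q$ which is at rest in frame $k$, has scale $\lambda$ and is centered at $P\in\cC_k(\frac12)$. Assume that
\[
n'=n+(\lambda/t)^{7/2}+\|G\|_{L^1L^2([t/C,Ct])}
\]
is small. Then, in any other frame, $\vec v$ is at distance $O(n')$ from $\vec Q$ at the time of $P$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the exterior of the double light cone of $P$. Then $Q\in\cS(\mathcal D)$, and the times in $\mathcal D\cap\cC_k(2)$ are comparable to $t$. We have
\[
\Box(v-Q)=\chi_k(f(v)-f(Q))+G-(1-\chi_k)f(Q),
\]
and multiplying the right side by $1_{\mathcal D}$ does not change the solution in $\mathcal D$. Apply the Strichartz estimates on finitely many intervals where $\|Q\|_{\cS(\mathcal D)}$ is small. They bound the truncated right side by $Cn'$ in $L^1L^2$.
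\end{proof}

\subsection{The advanced propagator}
Let $\cG$ be the advanced inverse of $\Box$. For $P=(t,x)$, $P'=(t',x')$ and $\Sigma=(t'-t)^2-|x'-x|^2$,
\begin{equation}\label{green}
\cG h(P)=\frac1{2\pi^2}\int_{t'>t}\delta_0'(\Sigma)h(P')\,dP'.
\end{equation}
Only the forward light cone $C(P)$ contributes (Huygens' principle).

Suppose that $\vec v$ is bounded in $\cE$, that $\Box v\in L^1_{\rm loc}L^2$, and that the energy of $v$ in $\{|x|>r_0t\}$ tends to $0$. The energy of a free wave in $\{|x|<r_0t\}$ tends to $0$. Hence the boundary term in Duhamel's formula tends weakly to $0$, and $v=\cG\Box v$. In particular, a pure multi-soliton satisfies
\begin{equation}\label{adv}
u=\cG f(u).
\end{equation}

Let $X=\partial_t+\mathbf v(x/t)\cdot\nabla$, where $\mathbf v$ is smooth and $\sup|\mathbf v|<1$. On $C(P)$ we have $X\Sigma\sim r:=t'-t$, with $X$ acting on $P'$. One or two integrations by parts in \eqref{green} give
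\begin{equation}\label{kir}
|\cG h|\lesssim\cK\Big(|Xh|+\frac{|h|}r\Big),\qquad|\partial\cG h|\lesssim\cK\Big(|X^2h|+\frac{|Xh|}r+\frac{|h|}{r^2}\Big),
\end{equation}
where $\cK h(P)=\int_{C(P)}r^{-2}h\,dx'$.

Let $B_s=\{s\le t\le2s,\ |x|\le t\}$. Denote by $\sT_s(v)$ the $L^{8/3}$ norm of the supremum of $|v|$ on each flow line of $X$ in $B_s$, the lines being labeled by their endpoint at $t=2s$. It bounds the $L^{8/3}$ norm of $v$ on $C(P)\cap B_s$ for all $P$. Integrating $X|v|^{8/3}$ along the flow gives
\begin{equation}\label{trace}
\sT_s(v)^{\frac83}\lesssim s\,[v]_s\Big(\frac1s\iint_{B_s\cup B_{2s}}|v|^{\frac{10}3}\Big)^{\frac12},\qquad[v]_s^2:=\frac1s\iint_{B_s\cup B_{2s}}|Xv|^2+\frac{v^2}{t^2}.
\end{equation}
Finally, $\|\phi\|_{\cL(O)}$ is the supremum of the $L^2_t$ norms of $1_O\phi$ along all curves with speed at most $\bar\ell$, for the best representative of $\phi$. Here $\bar\ell<1$ is fixed, as close to $1$ as needed.

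\begin{lemma}\label{schur}
Let $O\subset\{t\ge s\}$. Assume that the values of $x/t$ on $O$ lie in a compact subset of the open unit ball, at positive distance from its values on the support of $h$. If $|h|\le h_1h_2$, then $r\sim t'$ in $\cK h$ on $O$, and
\[
\|\cK h\|_{\cL(O)}\lesssim\sum_{s'=2^is,\ i\ge0}s'^{-2}\sup_{P\in O}\|h_1\|_{L^2(C(P)\cap B_{s'})}\|h_2\|_{L^2(B_{s'})}.
\]
Only the future of $O$ is involved on the right side.
\end{lemma}
\begin{proof}
Use the Cauchy--Schwarz inequality on each cone. For a curve $P(t)$ of speed at most $\bar\ell$, the map $(t,z)\mapsto P(t)+(|z|,z)$ is injective and its Jacobian is comparable to $1$.
\end{proof}
In particular, if $u$ and $v$ have bounded energy and $O=\cC_k(\frac12)\cap\{t\ge s\}$, then
\begin{equation}\label{basic}
\|\cG((1-\chi_k)f(u))\|_{\cL(O)}\lesssim s^{-1}\sup_{s'\ge s}[u]_{s'}^{\frac32},\qquad\||v|^{\frac43}\phi\|_{L^2(O\cap B_s)}\lesssim(s[v]_s)^{\frac12}\|\phi\|_{\cL(O)}.
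\end{equation}

\section{Pre-classification of pure multi-solitons}\label{S3}
Let $u$ be as in Theorem \ref{th2}. By \eqref{adv},
\[
u=\sum_{k=0}^Ku_k,\qquad u_k=\cG(\chi_kf(u)),
\]
where $f(u)$ is extended by $0$ for $t<T_0$. For $k\ge1$, put $G_k=\chi_kf(u)-f(u_k)$. We write $n_k$, $\sE_k$, $a_k^\pm$ for the quantities of Lemma \ref{one} attached to $\epsilon_ku_k$.

\begin{proposition}\label{pre}
The solution $u$ has asymptotic parameters, with $\lambda^\infty\ne0$. Let $\beta_k=2$ for $k\in\cI$ and $\beta_k=3$ for $k\in\cJ$. Then
\[
n_k(t)+\|G_k\|_{L^1L^2([t,\infty))}\lesssim t^{-\beta_k},\qquad\|u\|_{\cS(\{t'\ge t\}\setminus\bigcup_k\cC_k(1/4))}\lesssim t^{-\frac32}.
\]
In particular, $N(t)\lesssim t^{-2}$ for a suitable choice of the $p_k$.
\end{proposition}

\subsection{Self-similar variables}
Let $s=\log t$, $\xi=x/t$, $w=t^{3/2}u$, $A=1-\xi\otimes\xi$ and $D=\xi\cdot\nabla$. Then
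\begin{equation}\label{ss}
w_{ss}-2Dw_s-4w_s-\operatorname{div}(A\nabla w)-Dw+\tfrac{15}4w=f(w).
\end{equation}
Integrals in $\xi$ are over the unit ball. We take $\mathbf v(\xi)=\xi$ on a ball of radius close enough to $1$.

Choose the parameters in \eqref{pure} so that $\langle u-\epsilon_kW_{\ell_k,p_k},\cZ_{p_k}\rangle=0$. Set $\rho=\max_k\lambda_k/t$ and $\se=N+\rho^{3/2}$. Thus $\se$ bounds the energy norm of $u$ outside any fixed cones around the solitons. Differentiating the orthogonality conditions in either set of variables gives
\begin{equation}\label{mod}
|\dot\lambda_k|+|\dot\by_k-\ell_k|\lesssim\se,\qquad|\partial_s(\lambda_k/t)|\lesssim\|w_s\|_{L^2}.
\end{equation}
With $I_j=[j,j+1]$ and $\zeta=1-\sum_k\chi_k^{1/32}$, define
\begin{gather*}
\sd_j=\sup_{s\ge j}\Big(\se+\rho+\max_k\Big|\frac{\by_k}t-\ell_k\Big|\Big),\qquad\rho_j=\sup_{I_j}\rho,\qquad\omega_j^2=\int_{I_j}\!\int w^2+w_s^2,\\
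b_j=\int_{I_j}\!\int w_s^2+\zeta^8(A\nabla w\cdot\nabla w+w^2).
\end{gather*}
Then $\omega_j+b_j^{1/2}+[u]_{e^j}\lesssim\sd_j\to0$. Below, $J$ is large, $\sd=\sd_{J-3}$ and $j\ge J-3$. For a sequence $(a_j)$ we write $a_j^*=\sum_{i\ge0}e^{-i/2}a_{j+i}$.

As in \eqref{trace}, $\int\sup_{I_j}|w|^{8/3}d\xi\lesssim\omega_j$. Therefore
\begin{equation}\label{K1}
\|f(w)\|_{L^1_\xi H^1(I_j)}\lesssim\omega_j^{\frac32},\qquad\|\partial_sf(w)\|_{L^1_\xi L^2(I_j)}\lesssim(\sd\, b_j)^{\frac12}.
\end{equation}
Let $h=\zeta'(\xi)f(u)$, where $\zeta'$ is smooth and supported in $\{\zeta=1\}$. Let $O$ be a compact subset of the open ball that does not meet the support of $\zeta'$. The light cones issued from $I_j\times O$ meet $\{s\in I_{j+i}\}$ in the region $1-|\xi|\gtrsim e^{-i}$, where $|\nabla w|^2\lesssim e^iA\nabla w\cdot\nabla w$. Lemma \ref{schur}, with $h_1=|u|^{4/3}$ and $h_2=|\partial u|+|u|/t$, gives
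\begin{equation}\label{K2}
\sup_{\xi\in O}\big\|t^{\frac32}\cK(|\partial h|+|h|/t)\big\|_{L^2(I_j)}\lesssim\sd^{\frac12}(b^{\frac12})_j^*.
\end{equation}

\begin{lemma}\label{low}
For each $r_1<1$,
\[
\|w\|_{L^1_{|\xi|<r_1}L^2(I_j)}\lesssim(\omega^{\frac32})_j^*+\sd^{\frac12}(b^{\frac12})_j^*,\qquad\omega_j\lesssim\rho_j^*+(b^{\frac12})_j^*+\sd^{\frac12}\omega_j^*.
\]
\end{lemma}
\begin{proof}
We may assume $r_1>r_0$. Split the source in \eqref{adv} by a cut-off equal to $1$ near $\{|\xi|\le r_1\}$ and supported in the open ball. The outer part is bounded by \eqref{K2}. By \eqref{kir}, the inner part contributes to $|w(s,\xi)|$ at most
\[
C\int\Big(\frac{|f(w)|}{|\xi-\xi'|^3}+\frac{|\partial_sf(w)|}{|\xi-\xi'|^2}\Big)(s+\Theta(\xi,\xi'),\xi')\,d\xi'.
\]
Here $\xi'$ ranges over the support of the cut-off, and $\Theta\in[0,C]$ is the delay after which the light cone reaches the ray $\xi'$. The first estimate now follows from \eqref{K1}.

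For the second, we use $\omega_j\lesssim b_j^{1/2}+\|w\|_{L^2_{|\xi|<r_1}L^1(I_j)}$. Convolution with $|\xi|^{-2}$ maps $L^1$ to $L^2_{\rm loc}$, and convolution with $|\xi|^{-3}$ maps $L^{10/9}$ to $L^2$. Moreover, $\|f(w)\|_{L^{10/9}}\lesssim\rho+N^{4/3}\|w\|_{L^2}$ by \eqref{pure} and H\"older's inequality.
\end{proof}

\subsection{A monotonicity formula}
For $J<L\le\infty$, put $R^2=\sd^2+\sum_{j=J}^L\rho_j^3$.

\begin{lemma}\label{budget}
It holds $\sum_{j=J}^L(b_j+\omega_j^3)\lesssim R^2$.
\end{lemma}
\begin{proof}
We may assume $L<\infty$. Let $0\le\vartheta\le1$ be radial, equal to $1$ for $|\xi|\le r_0$ and to $0$ near $|\xi|=1$. Define $\fp$ by $A\nabla\fp=\vartheta\fp\xi$ and $\fp(0)=1$. Thus $\fp$ is smooth on the closed ball and equals $(1-|\xi|^2)^{-1/2}$ for $|\xi|\le r_0$. For a small $\eta_1>0$, let $\fq=\frac12(1-\vartheta)\fp+\eta_1\vartheta\zeta^8$, which is comparable to $\zeta^8$. Set
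\[
H=\int\fp\Big(\tfrac12w_s^2+\tfrac12A\nabla w\cdot\nabla w+\tfrac{15}8w^2-\tfrac3{10}|w|^{\frac{10}3}\Big)+\fq\,w(w_s-2Dw).
\]
Multiplying \eqref{ss} by $\fp w_s+\fq w$ gives
\begin{multline}\label{mono}
H'+\int(\fp+D\fp-\fq)w_s^2+\fq A\nabla w\cdot\nabla w+2\eta_1\vartheta\zeta^8w_sDw\\
=O\Big(\int_{|\xi|=1}(w^2+w_s^2)+\int\zeta^6(w^2+|ww_s|)+\int\zeta^8|w|^{\frac{10}3}\Big).
\end{multline}
Since $\fp+D\fp-\fq\ge\frac14$, the integral on the left controls $\int w_s^2+\zeta^8A\nabla w\cdot\nabla w$ if $\eta_1$ is small.

\emph{The error terms.} The time integral of the boundary term is a flux through $\{|x|=t\}$, so it is $O(\sd^2)$.

Next, for each $\eta>0$ there is $r_1<1$ such that
\[
\int\zeta^6w^2\le\eta\int\zeta^8A\nabla w\cdot\nabla w+C_\eta\|w\|_{L^1(|\xi|<r_1)}^2 .
\]
Indeed, by integration along radii, a boundary layer of width $h$ contributes at most $Ch|\log h|\int\zeta^8(A\nabla w\cdot\nabla w+w^2)$. On the remaining ball, use $\int\zeta^6w^2\le\|w\|_{L^1}^{4/7}\|\zeta^4w\|_{L^{10/3}}^{10/7}$ and the Sobolev inequality.

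The last term of \eqref{mono} is $o(1)\int(\zeta^8A\nabla w\cdot\nabla w+\zeta^6w^2)$. In the interior, this follows from the Sobolev inequality for $\zeta^4w$. Near the boundary, we use its anisotropic form
\[
\|w\|_{L^{10/3}}\lesssim\|(w,\partial_rw)\|_{L^2}^{1/5}\|(w,\nabla_{\rm ang}w)\|_{L^2}^{4/5},
\]
and the fact that $A$ does not degenerate in the angular directions.

\emph{The value of $H$.} Let $E_W$ be the energy of $W$. We claim that $H=KE_W+O(\sd^2)$. Up to $O(\sd^2)$,
\[
H=\int_{|x|<t}\fp(\xi)\Big(\tfrac12|\partial u|^2-\tfrac3{10}|u|^{\frac{10}3}+\partial_tu\ \xi\cdot\nabla u\Big)dx.
\]
Insert \eqref{pure}. The term that is linear in the remainder and involves the soliton $W_k=W_{\ell_k,p_k}$ would vanish if $\xi$ were replaced by $\ell_k$ and the integral taken over $\R^5$. It is therefore $O(\sd^2)$, since $\||\xi-\ell_k|\nabla W_k\|_{L^2}\lesssim\sd$. The energy and momentum densities of $W_k$ are even about its center. So, with $z=\by_k/t$, this soliton contributes
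\[
E_W\frac{1-z\cdot\ell_k}{\sqrt{(1-|z|^2)(1-|\ell_k|^2)}}+O(\rho^2)=E_W+O(\sd^2).
\]
Products of different solitons give $O(\rho^3)$, and the claim follows.

Now integrate \eqref{mono}, and use Lemma \ref{low} and Young's inequality for sequences. The indices outside $[J,L]$ are handled by $\omega_j+b_j^{1/2}\lesssim\sd$. With sums over $[J,L]$, we find
\[
\sum b_j\lesssim\sd^2+\sum\omega_j^3+\sd\sum b_j,\qquad\sum\omega_j^3\lesssim\sd^3+\sum\rho_j^3+\sd\sum(b_j+\omega_j^3).
\]
The lemma follows.
\end{proof}

\subsection{Energy of the components}
Assume that $R$ is small and $L<\infty$. By Huygens' principle,
\begin{equation}\label{comm}
u_k=\chi_ku-\cG([\Box,\chi_k]u).
\end{equation}
We do not know yet that $u_k$ has finite energy. In this subsection we therefore cut the last source off at $s=L+C$. For $s\le L+2$, this changes neither $\Box u_k$ nor the values of $u_k$ in $\{|x|\le t\}$.

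The part of the commutator with $s\in I_j$ is $O(b_j^{1/2})$ in $L^1L^2$. It generates a wave supported in $t+|x|\sim e^j$, and these supports have bounded overlap. So $u_k-\chi_ku$ is $O(R)$ in energy and in $\cS$ for $s\ge J-1$, and $n_k\lesssim R$.

Likewise, $u^e=(1-\sum_k\chi_k^{1/8})u$ solves \eqref{wave} up to a source supported in the sets $\cC_k(\frac14)\setminus\cC_k(\frac18)$. By the local theory, this source is $O((b_{j-1}+b_j)^{1/2})$ in $L^1L^2$ for $s\in I_j$. The corresponding retarded waves live in $t-|x|\sim e^j$. Hence $\|u^e\|_\cS\lesssim R$ for $J-1\le s\le L+2$.

\begin{lemma}\label{energy}
Let $\iota=0$ if all the signs are equal, and $\iota=1$ otherwise. Then
\[
\sup_{I_J}n_k^2\lesssim R^{\frac52}+\sd_L^2+\iota\sum_{j=J}^L\rho_j^3,\qquad\sum_{j=J}^L\rho_j^3\lesssim\sum_k\sup_{I_J}n_k^2+R^3.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the energy identity.} Let $\phi=u-u_k=\cG((1-\chi_k)f(u))$. In $\cC_k(\frac12)$ we have $|G_k|\lesssim|u|^{4/3}|\phi|+|\phi|^{7/3}$. By \eqref{basic} and the Strichartz bounds above, $G_k=O(R^2)$ in $L^1L^2$ on each $I_j$. So $a_k^\pm=O(R^2)$ by \eqref{one3}, and $\sE_k$ varies by $O(R^3)$ on each $I_j$. With $X_k=\partial_t+\ell_k\cdot\nabla$, \eqref{one2} becomes
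\[
\frac d{dt}\Big(\sE_k+\tfrac3{10}\int|u_k|^{\frac{10}3}-\chi_k|u|^{\frac{10}3}\Big)=-\tfrac3{10}\int(X_k\chi_k)|u|^{\frac{10}3}-\int\chi_kf(u)X_k\phi.
\]
The correction to $\sE_k$ is $O(R^3)$ in $L^1(I_j)$, by \eqref{basic} and \eqref{K1}. Multiply by a function $\varphi(s)$ that rises from $0$ to $1$ on $I_J$ and returns to $0$ on $I_L$. The term with $X_k\chi_k$ and the term with $(\chi_k-\tchi_k)f(u)$ contribute $O(R^{10/3})$. With $h_m=\tchi_mf(u)$, we obtain on $I_J$
\[
\sE_k=\iint\varphi\, h_kX_k\phi+O(R^3+\sd_L^2).
\]
Write $\phi=\sum_{m\ne k}\cG h_m+\cG h'$, where $m\geq1$. In $\iint\varphi h_k\,\cG(X_kh')$, integrate by parts in \eqref{green} along $X$, this time in the variable $P$. The result is at most
\[
C\iint(|X(\varphi h_k)|+\varphi|h_k|/t)\,\cK(|\partial h'|),
\]
which is $O(\sd^{1/2}R^2)$ by \eqref{K1}, \eqref{K2} and Lemma \ref{budget}.

\emph{Step 2: a positive kernel.} Let $\tau^2=t^2-|x|^2$, $\tau'^2=t'^2-|x'|^2$ and $d=\tau'^2-\tau^2$. Since $P'\cdot\partial_{P'}\Sigma=\Sigma+d$, we have $\delta_0'(\Sigma)=d^{-1}(P'\cdot\partial_{P'}+1)\delta_0(\Sigma)$. Hence
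\[
\cG h=\frac1{2\pi^2}\int_{t'>t}\delta_0(\Sigma)\Big(\frac{\tau'^2+3\tau^2}{2d^2}h-\frac1d\Big(P'\cdot\partial_{P'}+\frac72\Big)h\Big)dP'.
\]
For $h=t^{-7/2}\hat h(s,\xi)$, this reads
\begin{equation}\label{pos}
t^{\frac32}\cG h=\int(k_0\hat h+k_1\partial_s\hat h)(s+\Theta,\xi')\,d\xi',\qquad k_0>0.
\end{equation}
Here $k_0$, $k_1$ and $\Theta$ are smooth functions of $(\xi,\xi')$ for $|\xi|\le1$, $|\xi'|<1$, $\xi\ne\xi'$.

The field $X_k$ acts on the right side of \eqref{pos} as $t^{-1}(\partial_s-\frac32+(\ell_k-\xi)\cdot\nabla)$. We move one derivative of $\partial_s^2\hat h_m$ onto $\varphi\hat h_k$, and bound the terms that contain an $s$-derivative by \eqref{K1}. This gives
\[
\iint\varphi\,h_kX_k\cG h_m=-\iiint\varphi\,k_2\,\hat h_k(s,\xi)\hat h_m(s+\Theta,\xi')+O(\sd^{\frac12}R^2),
\]
where $k_2=\frac32k_0-(\ell_k-\xi)\cdot\nabla_\xi k_0$ is positive because $c_*$ is small.

In all cases the triple integral is $O(\sum\omega_j^3+R^3)$, hence $O(\sum\rho_j^3+R^3)$ by the last display in the proof of Lemma \ref{budget}. Suppose now that the signs are all equal, say to $+1$. Then $\|w_-\|_{L^{10/3}}\lesssim\sd$, and so
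\begin{equation}\label{neg}
\int_{I_j}\!\int w_-^{\frac73}\le\int_{I_j}\|w\|_{L^2}^{\frac32}\|w_-\|_{L^{10/3}}^{\frac56}\lesssim\sd^{\frac56}\omega_j^{\frac32}.
\end{equation}
Together with \eqref{K1}, this bounds the triple integral from below by $-C\sd^{5/6}R^2$. The first estimate follows from \eqref{one1}.

\emph{Step 3: the flux.} The function $u_k$ is a free wave in $\{|x|\ge t\}$. Therefore
\[
\int_J^{L+1}\!\!\int_{|\xi|=1}t^3u_k^2\lesssim\sup_{I_J}n_k^2+\sd^3.
\]
For $|\xi|=1$, apply \eqref{pos} to $\epsilon_k\chi_kf(u)$. The positive part of this source has integral at least $c\lambda_k^{3/2}$ near $\by_k$, and its negative part obeys \eqref{neg}. Using \eqref{K1}, and \eqref{mod} to account for the delay, we get
\[
\sup_{I_j}(\lambda_k/t)^{\frac32}\lesssim\Big|\int_{I_j}t^{\frac32}u_k\,ds\Big|+\sd^{\frac12}(\omega^{\frac32}+b^{\frac12})_j^*.
\]
Squaring and summing gives the second estimate.
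\end{proof}

\subsection{Proof of Proposition \ref{pre}}
\emph{Step 1: polynomial decay.} The sum $Y_J=\sum_{j\ge J}\rho_j^3$ is finite. This is clear if $\rho_j=o(1/j)$. For equal signs, suppose that it diverges, and choose $L$ such that $\sum_{j=J}^L\rho_j^3\in[\eta,2\eta]$. Lemma \ref{energy} gives $\eta\lesssim\eta^{5/4}+o(1)$ as $J\to\infty$, which is false for small $\eta$.

We may thus let $L\to\infty$. Then $n_k\to0$, and $\|\vec u_0\|_\cE\lesssim R^{7/3}$ for $s\geq J$. For equal signs, Lemma \ref{energy} gives $Y_J\lesssim\sd^{5/2}$. In both cases $\se\lesssim\sd^{5/4}+\iota Y_J^{1/2}$ for $s\ge J$. By \eqref{mod}, the quantities $\lambda_k/t$ and $\by_k/t-\ell_k$ solve $z_s=-z+O(\se)$. Hence, with $C$ independent of $M$,
\begin{equation}\label{rec}
\sd_{J+M}\le C(e^{-M}+\sd_J^{\frac14})\sd_J+C\iota Y_J^{\frac12}.
\end{equation}

If $\iota=1$, we claim that $Y_J=o(\sd_J^2)$. Otherwise there is $C_1\ge4C$ such that $\sd_J\le C_1Y_J^{1/2}$ for arbitrarily large $J$. Fix $M$ with $Ce^{-M}\le\frac18$. For such $J$,
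\[
Y_{J+M}\ge Y_J(1-MC_1^3Y_J^{\frac12})\ge\tfrac14Y_J,\qquad\sd_{J+M}\le\tfrac12C_1Y_J^{\frac12}\le C_1Y_{J+M}^{\frac12}.
\]
By induction $Y_{J+iM}\gtrsim i^{-2}$, which contradicts $\rho_j=o(1/j)$. In both cases, \eqref{rec} with $M$ large now yields $\se+\rho\lesssim t^{-3/4}$.

\emph{Step 2: the limits.} From now on, and in the following sections, we take $\mathbf v=\ell_k$ on $\cC_k(4)$. We also use the parameters of the components $u_k$, which differ from the previous ones by $o(\lambda_k)$. Let
\begin{gather*}
\bar n_k(t)=\sup_{t'\geq t}n_k,\qquad m_k(t)=\sup_{t'\ge t}\Big(n_k+\frac{\lambda_k}{t'}\Big),\\
m(t)=\sum_km_k(t)+\sup_{t'\ge t}\|\vec u_0\|_\cE,\qquad\bar\se(t)=\sum_{i\ge0}\sup_{t'\ge2^it}\se.
\end{gather*}
On $[t,\infty)$, the $\cS$ norms of $u^e$ and of $u_k-\chi_ku$ are $O(\bar\se(t))$, by the local theory and \eqref{comm}. Since $[u]_t\lesssim m(t)$ and $[u_k]_t\lesssim m_k(t)$, \eqref{basic} gives
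\begin{equation}\label{Gk}
\|G_k\|_{L^1L^2([t,2t])}\lesssim m_k^{\frac12}m^{\frac32}+\bar\se^{\frac73},\qquad\|\vec u_0\|_\cE\lesssim\bar\se^{\frac73}.
\end{equation}
By \eqref{one3} and \eqref{one4},
\[
\bar n_k(t)\le o(1)\bar n_k(t/2)+C\|G_k\|_{L^1L^2([t/2,\infty))}.
\]
Step 1 then gives $n_k\lesssim t^{-3/2}$, so the asymptotic parameters exist by \eqref{one1}. Consequently $m\lesssim t^{-1}$, $\bar\se\lesssim t^{-3/2}$ and $n_k\lesssim t^{-2}$.

If $k\in\cJ$, then $\lambda_k\lesssim\int_t^\infty n_k$, and the first bound in \eqref{Gk} is at most $\eta m_k+C_\eta t^{-3}$. We absorb $\eta m_k$ using the weight $t^2\min(t,M)$ and let $M\to\infty$. This gives $m_k\lesssim t^{-3}$.

\emph{Step 3: $\cI$ is not empty.} Suppose that it is. Then $\se\lesssim m\lesssim t^{-3}$, and \eqref{Gk} bounds $\|\vec u_0(t)\|_\cE$ and $\|G_k\|_{L^1L^2([t,\infty))}$ by $o(1/t)\,m(t)$. Let $\mathsf N(t)=\sum_k\int_t^\infty\bar n_k$, so that $\lambda_k\lesssim\mathsf N$. By \eqref{one2},
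\[
\nu_{\ell_k}|a_k^-|\le-\frac d{dt}(\lambda_k|a_k^-|)+Cn_k^2+C\lambda_k\|G_k\|_{L^2},
\]
and so $\int_t^\infty|a_k^-|=o(\mathsf N(t))$. Integrating \eqref{one4} gives $\mathsf N=o(\mathsf N)$. Thus $\mathsf N(t)=0$ for large $t$, which contradicts $\lambda_k>0$.\qed

\section{Linearization around a modulated soliton}\label{S4}
In this section we work in a rest frame, for $t\ge T\gg1$. Let $\beta\in\{2,3\}$, and let $p$ be a path such that $\lambda\sim t^{4-2\beta}$ and $|\dot p|\lesssim\rho$, where now $\rho=\lambda/t$. Put $\mu=\langle(x-\by)/\lambda\rangle$ and fix a small $\varepsilon>0$. From now on $s$ denotes a time. On $[s,2s]$, define
\begin{align*}
\|g\|_s&=\|\vec g\|_{L^\infty\cE}+\|g\|_\cS+\big\|\lambda^{-\frac12}\mu^{-\frac12-\varepsilon}(|\partial g|+|g|/(\lambda\mu))\big\|_{L^2},\\
\|F\|_s^*&=\inf_{F=F_1+F_2}\|F_1\|_{L^1L^2}+\|\lambda^{\frac12}\mu^{\frac12+\varepsilon}F_2\|_{L^2},\qquad|\bc|_s=\inf_{\bc=\bc_1+\bc_2}\|\bc_1\|_{L^1}+\|\lambda^{\frac12}\bc_2\|_{L^2}.
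\end{align*}
On this interval the weights are comparable to time-independent ones. The Strichartz and local energy estimates for the free equation (see \cite{MT}) therefore state that
\begin{equation}\label{free}
\|g\|_s\lesssim\|\vec g(t)\|_\cE+\|\Box g\|_s^*,\qquad t\in[s,2s].
\end{equation}
If $|\tilde Z|\lesssim\lambda^{-5/2}\mu^{-3}$, then splitting at $\mu=1/\rho$ gives
\begin{equation}\label{tail}
\|\bc\tilde Z\|_s^*\lesssim\rho^{-\varepsilon}|\bc|_s,\qquad\|\lambda^{-\frac12}\langle\partial_tg,\tilde Z\rangle\|_{L^2([s,2s])}\lesssim\rho^{-\varepsilon}\|g\|_s.
\end{equation}
The notation $a\lessapprox b$ means $a\lesssim s^{C\varepsilon}b$. A \emph{weight} is a positive nondecreasing function $\sw$ with $\sw'\le\mu_0\sw$, where $\mu_0>0$ is small and fixed.

Let $\bar p$ be a second path as above, with $|\bar p-p|\ll\lambda$ and $|\ddot{\bar p}|_s\le1$. Consider the following problem for $(g,\bc)$:
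\begin{equation}\label{lin}
\Box g-Vg+\bc(t)\cdot Z=F,\qquad\langle g,\cZ_{\bar p}\rangle=0.
\end{equation}
Here $V$, $Z$ and $a^\pm$ refer to $p$. The vector $\pi=\langle\partial_tg,Z\rangle$ satisfies
\begin{equation}\label{pi}
\dot\pi=\langle F,Z\rangle-\Gamma\bc+\langle\partial_tg,\partial_tZ\rangle,\qquad\|\partial_tZ\|_{L^2}\lesssim t^{-1}.
\end{equation}

\begin{proposition}\label{linear}
Let $2\le q\le5$ and $\|F\|_s^*=O(s^{-q})$. For each $\alpha\in\R$, \eqref{lin} has a unique solution such that $a^-(T)=\alpha$ and $\|\vec g(t)\|_\cE=O(t^{-1})$. For every weight,
\[
\sup_{s\ge T}\sw(s)s^{q-C\varepsilon}(\|g\|_s+|\bc|_s)\lesssim\sw(T)T^q|\alpha|+\sup_{s\ge T}\sw(s)s^q\|F\|_s^*.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: constant parameters.} Let $p=(1,0)$. The Fourier multiplier of $\cG$ in time is the operator $R(\tau)$ with kernel $e^{i\tau r}(1-i\tau r)/(8\pi^2r^3)$. Let $\mathcal H=\langle x\rangle^2L^2$. We recall the limiting absorption principle \cite{Ag}: $R(\tau)V$ is compact on $\mathcal H$, is continuous in $\tau\in\R$ and tends to $0$ at infinity, and $1-R(\tau)V$ is injective for $\tau\ne0$.

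Since $Z=R(0)VZ$, we have $R(\tau)Z=\tau^{-2}(R(\tau)-R(0))VZ$. The kernel of $\tau^{-2}(R(\tau)-R(0))$ is $O(1/r)$. So $R(\tau)Z$ is $O(\langle x\rangle^{-1})$, and it is continuous in $\mathcal H$. Consider, on $\mathcal H\times\mathbb C^6$, the operators
\[
(g,c)\mapsto\big(g-R(\tau)Vg+(1+\tau^2)c\cdot R(\tau)Z,\ \langle g,\cZ\rangle\big).
\]
They are compact perturbations of the identity, they depend continuously on $\tau$, and their limit $(g-c\cdot Z,\langle g,\cZ\rangle)$ at infinity is invertible.

They are also injective. Let $(g,c)$ be in the kernel. If $\tau\ne0$, then $1-R(\tau)V$ annihilates $g-(1+\tau^{-2})c\cdot Z$. This function is thus zero, and the constraint gives $c=0$. If $\tau=0$, pairing with $VZ$ gives $\Gamma c=0$. Then $g$ lies in the span of $Z$, so $g=0$.

The inverses are therefore uniformly bounded. By Plancherel's theorem, for $(g,\bc)$ square integrable and compactly supported in time,
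\begin{equation}\label{frozen}
g=\cG(Vg-\bc\cdot Z)+g^0\quad\Longrightarrow\quad\|g\|_{L^2\mathcal H}\lesssim\|g^0\|_{L^2\mathcal H}+\|\langle g,\cZ\rangle\|_{L^2}.
\end{equation}

\emph{Step 2: local decay.} We claim that
\begin{equation}\label{iled}
\|g\|_s+|\bc|_s\lessapprox M_s:=\|\vec g\|_{L^\infty([s,2s],\cE)}+\|F\|_s^*.
\end{equation}
Differentiating the constraint twice gives
\begin{equation}\label{cc}
\langle\bc\cdot Z,\cZ_{\bar p}\rangle=\langle g,(\Delta+V)\cZ_{\bar p}\rangle+\langle F,\cZ_{\bar p}\rangle+O\big((t^{-1}+|\ddot{\bar p}|)\|\vec g\|_\cE\big).
\end{equation}
Let $\bc_0$ be the contribution to $\bc$ of the first term on the right. Then $|\bc-\bc_0|_s\lesssim M_s$.

Cut $[s,2s]$ into intervals $I$ of length $s\rho^{2\varepsilon}$. On each of them, rescale so that $p=(1,0)$ at one endpoint, and write $V_0$, $Z_0$ for the frozen coefficients. We apply \eqref{frozen} to $(1_Ig,1_I\bc_0)$. The function $g^0$ consists of two truncated free waves, issued from the endpoints of $I$, and of
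\[
\cG1_I\big(F-(\bc-\bc_0)\cdot Z+(V-V_0)g-\bc_0\cdot(Z-Z_0)\big).
\]
We have $|\bc_0|\lesssim\|g\|_{\mathcal H}$, and $p$ varies by $O(\rho^{2\varepsilon})$ on $I$. By the free estimate and \eqref{tail}, the last two terms contribute a small multiple of $\|g\|_{L^2(I,\mathcal H)}$. So does $\langle g,\cZ\rangle$. Hence $\|g\|_{L^2(I,\mathcal H)}\lessapprox M_s$. Summing over the intervals and using \eqref{free} gives \eqref{iled}.

\emph{Step 3: energy.} Let $H=\frac12\int(|\partial g|^2-Vg^2)-\frac12\pi\cdot\Gamma^{-1}\pi$. By \eqref{pi}, the terms with $\bc$ cancel in its derivative:
\[
\dot H=\langle F,\partial_tg-Z\cdot\Gamma^{-1}\pi\rangle-\tfrac12\int\partial_tV\,g^2-\pi\cdot\Gamma^{-1}\langle\partial_tg,\partial_tZ\rangle.
\]
Thus $\int_s^{2s}|\dot H|\lessapprox\|F\|_s^*\|g\|_s+\rho^{1/2}\|g\|_s^2$ by \eqref{tail}. The constraint gives $\langle\partial_tg,\cZ_{\bar p}\rangle=O(\rho\|\vec g\|_\cE)$, and therefore
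\[
c\|\vec g\|_\cE^2\le H+C(a^+)^2+C(a^-)^2.
\]
Finally, $\dot a^\pm=\pm\nu a^\pm/\lambda+\langle F,Y_p\rangle+O(t^{-1}\|\vec g\|_\cE)$. Integrate $H$ and $a^+$ from infinity, integrate $a^-$ from $T$, and use \eqref{iled}. The terms carrying a power of $\rho$ are absorbed. To make the left side finite beforehand, replace $\sw s^q$ by $s\min(\sw s^{q-1},M)$ and let $M\to\infty$. This proves the estimate and the uniqueness.

\emph{Step 4: existence.} Eliminating $\bc$ by \eqref{cc} gives a well-posed linear equation which preserves the constraint. Solve it backwards from a time $T'$. As final data take a multiple of $(\lambda Y_p/\nu,-Y_p)$, corrected by elements of the span of $Z$ so that the constraint and its derivative hold. Then $H(T')=a^+(T')=0$, so the estimate is valid on $[T,T']$. It shows that the affine map from the multiple to $a^-(T)$ is injective, hence onto. Take a weak limit as $T'\to\infty$.
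\end{proof}

\section{Construction of a family of multi-solitons}\label{S5}
\subsection{The system of components}
Fix admissible parameters. Let $W_k^\infty=\epsilon_kW_{\ell_k,(\lambda_k^\infty,\ell_kt+\by_k^\infty)}$ for $k\in\cI$, and $W_k^\infty=0$ for $k\in\cJ\cup\{0\}$. Put $u^\infty=\sum_kW_k^\infty$ and $\phi_k^\infty=u^\infty-W_k^\infty$.

We use a time function adapted to all the frames,
\[
\theta=\max\big(c_0t,\min(t,t_1,\dots,t_K)\big),\qquad\Omega_s=\{\theta\ge s\}.
\]
For small $c_0$ and $c_*$, it equals $t_k$ on $\cC_k(16)$. The set $\Omega_s$ contains the future of each of its points, and $\{t\ge s/c_0\}\subset\Omega_s\subset\{t\ge s\}$.

We look for a solution $\sum_{k=0}^KU_k$ of \eqref{wave} in $\Omega_T$, where
\begin{align}
U_k&=\cG\big(\chi_k(f(U_k+\phi_k^\infty+\psi_k)-f(\phi_k^\infty))\big),\qquad k\ge1,\label{sys1}\\
U_0&=\cG\Big(\chi_0f(U_0+\phi_0^\infty+\psi_0)+\sum_{k\ge1}\chi_kf(\phi_k^\infty)\Big),\label{sys2}\\
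\psi_k&=\sum_{0\le m\le K,\ m\ne k}(1-\tchi_m)(U_m-W_m^\infty),\qquad\tchi_0:=0.\label{sys3}
\end{align}
By \eqref{sys3}, $U_k+\phi_k^\infty+\psi_k=\sum_mU_m$ on the support of $\chi_k$. For a function $\psi=\cG\Box\psi$, let $\|\psi\|_{\cY_s}$ be the norm of $1_{\Omega_s}\Box\psi$ in the sum of the spaces $L^1L^2$ of the $K+1$ frames. It controls the energy and the $\cS$ norm in $\Omega_s$, in every frame. We measure the fields by
\[
D_k(\psi)(s)=s^{\frac32}\|\psi\|_{\cY_s}+s^{\frac52}\|\psi\|_{\cL(\Omega_s\cap\cC_k(1/2))},
\]
where the last term is omitted for $k=0$.

\subsection{One soliton in a given field}
Fix $k\ge1$. We work in frame $k$, drop the index, and assume $\epsilon_k=1$. The asymptotic line of the soliton is $\{x=\bar\by\}$ for some $\bar\by$, and
\begin{equation}\label{field}
\phi^\infty=\Phi t^{-3}+O(t^{-4}\langle x\rangle)\quad\text{on }\cC(2).
\end{equation}
Let $p^0=(\lambda^0,\bar\by)$, where $\lambda^0$ and the exponents $\beta,\beta'$ are given by
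\begin{alignat*}{4}
\lambda^0&=\lambda^\infty+\tfrac12\kappa\Phi(\lambda^\infty)^{\frac12}t^{-1},\qquad&\beta&=2,\quad&\beta'&=\tfrac94\qquad&&\text{if }k\in\cI,\\
\lambda^0&=(\kappa\Phi/6)^2t^{-2},&\beta&=3,&\beta'&=4&&\text{if }k\in\cJ.
\end{alignat*}
In both cases $\ddot\lambda^0=\kappa\Phi t^{-3}(\lambda^0)^{1/2}+O(t^{-\beta-2})$. For a path $z$ tending to $0$, set
\[
\mathsf D(z,g)(s)=\sup_{t\ge s}\big(t^\beta|\dot z(t)|+t^{\beta+\frac14}\|g\|_t\big).
\]
The prefix $\delta$ denotes the difference between two configurations.

\begin{lemma}\label{inner}
Let $T$ be large, $|\alpha|<T^{-\beta'-1/8}$, and $D(\psi)\le s^{-2/3}$ for $s\geq T$. Then \eqref{sys1} has a unique solution $U=W_p+g$ on $\{t\ge T\}$ such that
\[
\langle g,\cZ_{p^0}\rangle=0,\qquad a^-(T)=\alpha,\qquad p-p^0\to0,\qquad\mathsf D(p-p^0,g)\le s^{-\frac1{10}}.
\]
It satisfies $\|g\|_s+|\ddot p|_s\lesssim s^{-\beta'-1/9}$. For two sets of data and any weight,
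\begin{equation}\label{lip}
\sup_s\sw\,\mathsf D(\delta p,\delta g)\lesssim\sup_s\sw\,D(\delta\psi)+\sw(T)T^4|\delta\alpha|.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi=\phi^\infty+\psi$ and $Q(a,b)=f(a+b)-f(a)-f'(a)b$. The equation for $U$ is \eqref{lin} with $\bar p=p^0$, $\bc=\ddot p$ and
\begin{align*}
F&=\tchi V\phi-\partial_p^2W_p(\dot p,\dot p)+F^1,\\
F^1&=\chi\big(Q(W_p,g+\phi)-f(\phi^\infty)\big)+(\chi-\tchi)V\phi-(1-\chi)(f(W_p)+Vg).
\end{align*}

\emph{Estimates of the source.} We work on $[s,2s]$. For the moment we use only $\lambda\sim s^{4-2\beta}$, $|\dot p|\lesssim s^{-\beta}$, $\|g\|_s\le1$ and $D=D(\psi)\le1$. The $\cL$ norm and \eqref{tail} give
\begin{equation}\label{src1}
\|\chi V\psi\|_{L^1L^2}\lesssim s^{-\beta}D,\qquad\|\tchi V\phi\|_s^*+\|\partial_p^2W_p(\dot p,\dot p)\|_s^*\lessapprox\lambda s^{-\frac52}.
\end{equation}
With $b=g+\psi$, we have on $\cC(2)$
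\[
|Q(W_p,\phi^\infty+b)-f(\phi^\infty)|\lesssim t^{-4}W_p+(t^{-3}W_p^{\frac13}+t^{-4})|b|+W_p^{\frac13}b^2+|b|^{\frac73}.
\]
By H\"older's inequality,
\begin{equation}\label{hold}
\|W_p^{\frac13}b_1b_2\|_{L^1L^2}\lesssim\|Vb_1\|_{L^1L^2}^{\frac14}\|b_1\|_\cS^{\frac34}\|b_2\|_\cS.
\end{equation}
Since $\|Vg\|_{L^1L^2}\lesssim\rho^{-1/2}\|g\|_s$, we obtain
\begin{equation}\label{src2}
\|F^1\|_{L^1L^2}\lesssim\lambda s^{-3}+s^{-\frac72}D+s^{-\beta-\frac38}D^2+s^{-2}\|g\|_s+\rho^{-\frac18}\|g\|_s^2.
\end{equation}
Under the bounds of the lemma, it follows that $\|F\|_s^*\lessapprox s^{-\beta'-1/6}$ and $\|F^1\|_{L^1L^2}\lesssim s^{-\beta-1}$.

For differences, let $\Xi=\mathsf D(\delta p,\delta g)+D(\delta\psi)$, so that $|\delta p|\lesssim\lambda\Xi$. Use \eqref{hold} together with $|a\,\partial_aQ|\lesssim|a|^{1/3}b^2$ and $|\partial_bQ|\lesssim|a|^{1/3}|b|+|b|^{4/3}$. This gives
\begin{equation}\label{src3}
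\|\delta F\|_s^*+\|\delta F^1\|_{L^1L^2}\lessapprox s^{-\beta-\frac38}\Xi.
\end{equation}

\emph{The fixed point.} Given $(p,g)$, let $(g',\bc)$ be the solution from Proposition \ref{linear}. Then $\|g'\|_s+|\bc|_s\lesssim s^{-\beta'-1/9}$. Define $p'$ by $p'-p^0\to0$ and
\[
\Gamma\dot p'=-\langle\partial_tg',Z\rangle-\int_t^\infty\big(\langle F,Z\rangle+\langle\partial_tg',\partial_tZ\rangle\big).
\]
Then $\ddot p'=\bc$ by \eqref{pi}, so the fixed points of $(p,g)\mapsto(p',g')$ are the solutions we seek. By \eqref{flat}, the term quadratic in $\dot p$ does not contribute to $\langle F,Z\rangle$. Also $\int VZ=\partial_p\int f(W_p)=\Gamma(\kappa\lambda^{1/2},0)$. With \eqref{field} and \eqref{src1}, we find
\begin{equation}\label{ode}
\dot p'=-\int_t^\infty(\kappa\Phi t'^{-3}\lambda^{\frac12},0)\,dt'+O(t^{-\beta-\frac13}).
\end{equation}

The difference $\delta g'$ solves \eqref{lin} with source $\delta F+\delta V\,g'-\bc\cdot\delta Z$, and its stable coordinate at $T$ is $\delta\alpha+O(\Xi(T)\|g'\|_T)$. By \eqref{src3} and Proposition \ref{linear}, $\|\delta g'\|_s\lesssim s^{-\beta-1/3}\Xi$ in weighted supremum norms, up to the contribution of $\delta\alpha$. The difference of the error terms in \eqref{ode} obeys the same bound, with an additional $O(s^{-\beta}D(\delta\psi))$.

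It remains to consider the main term of \eqref{ode}. Its Lipschitz constant for $\mathsf D$ is $O(1/T)$ if $k\in\cI$. If $k\in\cJ$, then $|\delta\lambda|\le\frac12t^{-2}\mathsf D$ and $\frac12\kappa\Phi t^{-3}\lambda^{-1/2}=(3+o(1))t^{-2}$, so the constant is $\frac12+o(1)$. The map therefore preserves the ball and contracts it, and \eqref{lip} follows.
\end{proof}

Each $U_k$ is extended to all of $\Omega_T$ by \eqref{sys1}. Equation \eqref{sys2} is a small data problem. Its solution satisfies $\|U_0\|_{\cY_s}\lesssim s^{-7/2}$ and $\|\delta U_0\|_{\cY_s}\lesssim s^{-7/2}D_0(\delta\psi_0)$.

\subsection{Coupling the components}
Let $\mathcal A_T=\{\alpha\in\R^K:|\alpha_k|<T^{-\beta_k'-1/8}\}$.

\begin{proposition}\label{outer}
For $T$ large and $\alpha\in\mathcal A_T$, the system \eqref{sys1}--\eqref{sys3} has a unique solution such that $D_k(\psi_k)\le s^{-2/3}$ and the $U_k$ are those constructed above. It satisfies $D_k(\psi_k)\lesssim s^{-3/4}$. Two such solutions satisfy
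\[
D_k(\delta\psi_k)+\mathsf D(\delta p_k,\delta g_k)\lesssim T^4e^{-\mu_0(s-T)}|\delta\alpha|.
\]
\end{proposition}
\begin{proof}
Given $(\psi_k)$, solve \eqref{sys1}--\eqref{sys2}, and let $\psi_k'$ be the right side of \eqref{sys3}. Let $\Xi(s)$ be the supremum over $[s,\infty)$ of all the quantities $D_m(\delta\psi_m)$ and $\mathsf D(\delta p_m,\delta g_m)$. In view of \eqref{lip}, it suffices to prove
\begin{equation}\label{gain}
D_k(\psi_k')\lesssim s^{-\frac34},\qquad D_k(\delta\psi_k')\lesssim s^{-\frac12}\Xi.
\end{equation}

For $m\ge1$,
\begin{equation}\label{ext}
\Box\big((1-\tchi_m)(U_m-W_m^\infty)\big)=(1-\tchi_m)(\Box U_m-f(W_m^\infty))-[\Box,\tchi_m](U_m-W_m^\infty).
\end{equation}
In $L^1L^2(\Omega_s)$, the first term on the right is $O(s^{-7/2})$ and the second is $O(s^{-9/4})$. Their differences are $O(s^{-9/4}\Xi)$. This settles the $\cY$ norms.

Let $v_m=U_m+\phi_m^\infty+\psi_m$. On $\cC_k(\frac12)$,
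\[
\psi_k'=\sum_{m\ne k}\cG\big(\chi_m(f(v_m)-f(u^\infty))\big)+\cG h,
\]
where $h=(1-\chi_k)f(u^\infty)+\chi_kf(\phi_k^\infty)-\sum_{m\ne k}f(W_m^\infty)$. For $i\le2$, we have $|X^ih|\lesssim t^{-3-i}(t^{-4}+\sum_{m\in\cI\setminus\{k\}}\langle x_m\rangle^{-4})$. So $|\cG h|+t|\partial\cG h|\lesssim t^{-5}$ by \eqref{kir}.

For the other terms, use
\begin{equation}\label{Xf}
|X(f(v)-f(\tilde v))|\lesssim|v|^{\frac43}|X(v-\tilde v)|+(|v|+|\tilde v|)^{\frac13}|v-\tilde v||X\tilde v|.
\end{equation}
All the functions $v$, $\tilde v$ at hand satisfy $\sT_s\lesssim1$ and $[\,\cdot\,]_s\lesssim s^{-1}$. Lemma \ref{schur} gives
\begin{equation}\label{Ldiff}
s^{\frac52}\big\|\cG\big(\chi_m(f(v)-f(\tilde v))\big)\big\|_{\cL(\Omega_s\cap\cC_k(1/2))}\lesssim\sup_{s'\ge s}\big(s'[v-\tilde v]_{s'}+\sT_{s'}(v-\tilde v)\big).
\end{equation}
We estimate the right side piece by piece, using \eqref{trace}. The term $\epsilon_mW_{p_m}-W_m^\infty$ contributes $s^{-1}$ if $m\in\cI$ and $s^{-3/4}$ if $m\in\cJ$. Its differences contribute the same amounts multiplied by $\Xi$. The terms $g_m$, $U_0$, $\psi_m$ and their differences contribute $s$ times their energy norm. This proves \eqref{gain}.
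\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The sum $S_\alpha^T=\sum_kU_k$ solves \eqref{wave} in $\Omega_T$. By Lemma \ref{frame}, it is a pure multi-soliton with the given asymptotic parameters. The limit of $t^2\lambda_k$ comes from $\lambda^0$, since $t_k/t\to\sqrt{1-|\ell_k|^2}$ along the soliton. The bound on $N$ is in Proposition \ref{pre}.

By Proposition \ref{outer}, $\Box\,\delta U_k$ is $O(e^{-\mu_0s/2}|\delta\alpha|)$ in $L^1L^2(\Omega_s)$, with a constant depending on $T$. This gives the continuity and the exponential decay of differences. If two of these solutions agree for large $t$, they agree in $\Omega_T$ by finite speed of propagation. They then have the same components, and the same $\alpha$.

By Proposition \ref{linear}, $\|g_k\|_s\le C_Ts^{-\beta_k'-1/7}$. So for $T'$ large in terms of $T$, every $S_\alpha^T$ equals some $S_{\alpha'}^{T'}$. The map $\alpha\mapsto\alpha'$ is continuous and injective, hence open. The set of all the $S_\alpha^T$ is thus an increasing union of open $K$-cells. By Brown's theorem \cite{Br}, such a union is homeomorphic to $\R^K$. This provides the parametrization by $\bA$.
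\end{proof}

\section{Classification of multi-solitons}\label{S6}
Part (1) of Theorem \ref{th2} is contained in Proposition \ref{pre}. Let now $u$ be a pure multi-soliton with admissible asymptotic parameters. Define
\[
U_k=\cG\big(\chi_k(f(u)-f(\phi_k^\infty))\big)\quad(k\ge1),\qquad U_0=u-\sum_{k\ge1}U_k,
\]
and define $\psi_k$ by \eqref{sys3}. These functions solve the system of Section \ref{S5}. By Proposition \ref{pre} and Lemma \ref{frame}, both $u_k$ and $U_k$ are at distance $O(t_k^{-\beta_k})$ from the soliton family in frame $k$. Set
\[
\cB=\Big\{k\in\cJ:\liminf_{t\to\infty}t^2\lambda_k(t)=0\Big\}.
\]

\subsection{The solitons outside \texorpdfstring{$\cB$}{B}}
\begin{lemma}\label{embed}
It holds $D_k(\psi_k)\lesssim s^{-3/4}$ for all $k$. For $k\ge1$ outside $\cB$ and $T$ large, $U_k$ is one of the solutions of Lemma \ref{inner}.
\end{lemma}
\begin{proof}
The formulas \eqref{ext} and \eqref{Ldiff} require no lower bound on the scales. With Proposition \ref{pre}, they give $D_k(\psi_k)\lesssim s^{-1/2}$. The only contributions that may exceed $s^{-3/4}$ come from the remainders of the solitons in $\cI$.

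Let $k\notin\cB$, and decompose $U_k=W_p+g$ in frame $k$ by Lemma \ref{one}. Then $\|\vec g\|_\cE+|\dot p|\lesssim t^{-\beta}$. The local theory on intervals of length $\lambda$, together with \eqref{cc}, gives $\|g\|_s+|\ddot p|_s\lesssim\rho^{-1/2}s^{-\beta}\lesssim s^{-3/2}$. So Proposition \ref{linear} applies with $\bar p=p$.

For $k\in\cI$, \eqref{src1} and \eqref{src2} now give $\|g\|_s\lessapprox s^{-5/2}$. This proves the first claim. For $k\in\cJ$, two applications then give $\|g\|_s\lessapprox s^{-21/8}$ and $\|g\|_s\lessapprox s^{-25/6}$.

Thus \eqref{ode} holds with $p'=p$. If $k\in\cJ$, integrating it shows that $z(t)=\sup_{t'\ge t}|\log(\lambda/\lambda^0)|$ satisfies $z\le\frac12z+O(t^{-1/3})$. In both cases we get $|\dot p-\dot p^0|\lesssim t^{-\beta-1/3}$. We can therefore impose the orthogonality to $\cZ_{p^0}$ instead, and repeat the argument with $\bar p=p^0$. The resulting bounds are stronger than those required in Lemma \ref{inner}.
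\end{proof}

If $\cB=\emptyset$, then Lemma \ref{embed} and Proposition \ref{outer} show that $u=S_\alpha^T$, and Theorem \ref{th2} is proved. We assume from now on that $\cB\ne\emptyset$, and we seek a contradiction.

\subsection{A regular background}
The construction of Section \ref{S5} applies to the solitons outside $\cB$, even if there is only one of them. It uses the same $\theta$, $u^\infty$ and $\Phi_k$. For large $T$, let $S$ be the resulting solution in $\Omega_T$ whose parameters $\alpha_k$ are those of the $U_k$ at time $T$. All the constants below are independent of $T$.

\begin{lemma}\label{reg}
In $\Omega_T$, one has $\sT_s(XS)\lesssim s^{-1}$. For $k\in\cB$, in $\Omega_s\cap\cC_k(2)$ and in frame $k$,
\[
\|\partial S\|_\cS+\|\partial^2S\|_{L^\infty L^2}\lesssim s^{-2},\qquad|S-u^\infty|\lesssim s^{-\frac{13}4},\qquad\|\partial S\|_\cL\lesssim s^{-\frac72}.
\]
\end{lemma}
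\begin{proof}
\emph{Step 1: one more derivative.} We show that the iteration of Proposition \ref{outer}, started at $\psi=0$, preserves the bounds $D_m(\partial\psi_m)\le s^{-1/2}$.

Differentiate $\Box g=Vg-\ddot p\cdot Z+F$ in $x$. In the norm $\|\cdot\|_s^*$, the first two terms give $\lessapprox\lambda^{-1}s^{-\beta'-1/9}\lesssim s^{-2-1/9}$. By the estimates in the proof of Lemma \ref{inner}, the last one gives $\lessapprox s^{-5/2}+s^{-1}\|\nabla g\|_\cS$. Here we use $\|\chi W_p^{1/3}(g+\phi)^2\|_{L^1L^2}\lesssim\lambda s^{-5/2}$. The free estimates yield
\[
\|\nabla\vec g\|_{L^\infty\cE}+\|\partial g\|_\cS\lesssim s^{-2-\frac1{10}}.
\]
To justify this, use difference quotients of step $h$. Integrate backwards from infinity if $m\in\cI$, and from a time at which $\lambda=|h|$ if $m\in\cJ$. The equation also gives
\[
\partial_t^2U_m=\Delta g+\chi\big(f(U_m+\phi)-f(\phi^\infty)\big)-f(W_p).
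\]
This is $O(s^{-2})$ in $L^2$, and $O(s^{-2-1/10})$ outside $\cC_m(\frac14)$. Differentiating \eqref{ext} and \eqref{sys2}, we get $\|\partial\psi_m'\|_{\cY_s}\lesssim s^{-2-1/10}$.

Next, $[Xv_m]_s\lesssim s^{-2}$ and $\|Xv_m\|_{L^{10/3}}\lesssim s^{-1}$, so $\sT_s(Xv_m)\lesssim s^{-1}$ by \eqref{trace}. We have
\[
|X^2f(v)|\lesssim|v|^{\frac43}|X^2v|+(|v|^{\frac13}|Xv|)\,|Xv|.
\]
The second estimate in \eqref{kir} and Lemma \ref{schur} then give $\|\partial\psi_m'\|_\cL\lesssim s^{-7/2}$. This closes the induction. Passing to the limit, we obtain $[XS]_s\lesssim s^{-2}$, $\sT_s(XS)\lesssim s^{-1}$, and the first displayed bound of the lemma on all of $\cC_k(16)$.

\emph{Step 2: the empty cones.} For $a\in\{3,7\}$, write $S=S'+S''$ with $S''=\cG(\chi_k^af(S))$. On $\cC_k(a-1)$, the arguments just used give
\[
\|S'-u^\infty\|_\cL\lesssim s^{-\frac{13}4},\qquad\|\partial S'\|_\cL\lesssim s^{-\frac72}.
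\]
By the Sobolev inequality on timelike lines, $|S'-u^\infty|\lesssim s^{-27/8}$ there.

By Huygens' principle, the values of $S''$ in this cone at time $s$ depend only on times comparable to $s$. Rescale these times to unit size. Then $S$ is $O(s^{-1})$ in $L^\infty H^2$ on the cone, so $\nabla^2(\chi_k^af(S))$ is $O(s^{-7/3})$ in $L^\infty L^{30/19}$. The Strichartz estimate for the pair $(\frac{15}4,\frac{30}{11})$ bounds $S''$ by $Cs^{-7/3}$ in $\dot H^{13/5}\cap\dot H^1\subset L^\infty$. In the original variables, $|S''|\lesssim s^{-23/6}$. With $a=7$, this proves the pointwise bound on $\cC_k(6)$.

With $a=3$, the rescaled $\nabla^2(\chi_k^af(S))$ is now $O(s^{-7/3})$ in $L^1L^2$. By the Radon inversion formula, a free wave has the form $\int_{\mathbb S^4}\Psi(t+\omega\cdot x,\omega)\,d\omega$, where $\|\Psi\|_{L^2}$ is comparable to the $\dot H^2\times\dot H^1$ norm of its data. This norm therefore controls the $\cL$ norm. In the original variables we obtain $\|\partial S''\|_\cL\lesssim s^{-13/3}$.
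\end{proof}

\subsection{Comparison with the background}
For $k\in\cB$, let $\lambda_k$ and $a_k^-$ now refer to $u_k$ in frame $k$, and let
\[
\sigma(T)=\max_{k\in\cB}\ \sup_{t\ge T}\Big(t^2\lambda_k(t)+(t^3|a_k^-(t)|)^{\frac43}\Big).
\]
This function is positive, bounded and nonincreasing. Let $\sigma$ be any number such that $\sigma(T)\le\sigma\lesssim1$. For $0\le m\le K$, we now set
\[
v_m=\cG\big(\chi_m(f(u)-f(S))\big),\qquad\vartheta_m=\sum_{l\ne m}(1-\tchi_l)v_l.
\]
Thus $u-S=v_m+\vartheta_m$ on the support of $\chi_m$.

For $k\in\cB$, decompose $v_k=W_p+g$ in frame $k$ by Lemma \ref{one}, taking $\epsilon_k=1$ as before. By Lemma \ref{reg}, $u_k-v_k$ is $O(t^{-7/2})$ in $\cE$ and $O(t^{-4})$ in $\dot H^2\times\dot H^1$. So $\lambda/\lambda_k\to1$ and $a^-=a_k^-+O(\lambda t^{-4})$. Moreover,
\[
M=\max_{k\in\cB}\ \sup_{t\ge T}t^3(n+\lambda/t)\lesssim1.
\]

\begin{lemma}\label{compare}
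It holds $M\lesssim\sigma^{3/4}$. For $k\in\cB$ and $v=v_k$,
\begin{gather}
\Box v=f(v)+\chi f'(v)S+G',\qquad\|G'\|_{L^1L^2([s,\infty))}\lesssim Ms^{-4},\label{eqv}\\
|a^-(t)|\lesssim e^{-c(t-T)T^2/\sigma}|a^-(T)|+Mt^{-4}.\label{am}
\end{gather}
\end{lemma}
\begin{proof}
\emph{The fields.} For $m\ge1$ outside $\cB$, the components of $u$ and of $S$ both come from Lemma \ref{inner}. They have the same $\alpha_m$, and their fields differ by $\vartheta_m$ on the support of $\chi_m$. So the contributions of these $v_m$, and of $v_0$, to the quantities $D_l(\vartheta_l)$ are bounded as in \eqref{lip} and \eqref{gain}.

Let $k\in\cB$. The analogue of \eqref{ext} gives
\[
\|(1-\tchi_k)v_k\|_{\cY_s}\lesssim Ms^{-3}+s^{-2}\|\vartheta_k\|_{\cY_s}.
\]
For the $\cL$ norm, apply Lemma \ref{schur} to \eqref{Xf}, with $h_1=(|u|+|S|)^{1/3}|XS|$ and $h_2=|u-S|$ in the last term. Since $\sT_s(XS)\lesssim s^{-1}$, the right side of \eqref{Ldiff} is replaced by the supremum of $s'[v_k+\vartheta_k]_{s'}$, and $[v_k]_s\lesssim Ms^{-3}$.

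We use the weights $\min(s,s_0)^{3/2}$, absorb the terms in $\vartheta$, and let $s_0\to\infty$. The result is $D_l(\vartheta_l)\lesssim Ms^{-3/2}$ for all $l$.

\emph{The equation.} In \eqref{eqv},
\[
G'=\chi\big(f(S+v+\vartheta_k)-f(S+v)\big)+\chi\big(Q(v,S)-f(S)\big)-(1-\chi)f(v).
\]
The second term is $O(\chi|S|^{4/3}|v|)$, and $\|\chi v\|_{L^2}\lesssim Mt^{-2}$. In the first one, we bound $|v|^{4/3}|\vartheta_k|$ on $\cC(\frac12)$ by \eqref{basic}. The remaining terms are controlled by the $\cS$ norms of $S$, $\vartheta_k$ and $(1-\tchi)v$. This proves \eqref{eqv}.

Since $\|\chi f'(v)S\|_{L^2}\lesssim t^{-4}$ and $\lambda\le Mt^{-2}$, \eqref{one2} gives \eqref{am} and $|a^+|\lesssim Mt^{-4}$.

\emph{The energy.} Integrating \eqref{one2} by parts in time,
\[
\sE(t)=\int\chi Sf(v)+\int_t^\infty\!\!\int\partial_t(\chi S)f(v)+O(M^2t^{-7}).
\]
On $[s,2s]$, write $x=\by+\lambda z$. For $|z|\le cs^3/M$, these curves are uniformly timelike. By the pointwise and $\cL$ bounds of Lemma \ref{reg}, this part of $W_p^{7/3}$ contributes $O(\sigma^{3/2}s^{-6})$. The rest of $v$ is $O(Ms^{-3})$ in $L^{10/3}$, and it contributes $O(M^2s^{-8})$. Hence $|\sE|\lesssim\sigma^{3/2}t^{-6}+M^2t^{-7}$. By \eqref{one1}, $M\lesssim\sigma^{3/4}+T^{-1/2}M$.
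\end{proof}

\subsection{Convexity of the scale}
\begin{lemma}\label{convex}
Let $k\in\cB$, $T_i\to\infty$, $\sigma_i\ge\sigma(T_i)$ and $\sigma_i\to\sigma_*\in[0,\infty)$. A subsequence of
\[
\Lambda_i(r)=\sigma_i^{-1}T_i^2\,\lambda_k\big(T_i(1+\sigma_i^{\frac14}r)\big)
\]
converges locally uniformly on $[0,\infty)$ to a function $\Lambda$ with values in $[0,1]$ such that, in distributions,
\[
(\Lambda^2)''\ge2\kappa\Phi_k(1+\sigma_*^{\frac14}r)^{-3}\Lambda^{\frac32}.
\]
\end{lemma}
\begin{proof}
Drop the index $i$, and let $\bar\lambda=\sigma T^{-2}$ and $\bar n=\sigma^{3/4}T^{-3}$. The unit of time is $\sigma^{1/4}T=\bar\lambda/\bar n$. By Lemma \ref{compare}, $|\dot p|\lesssim n\lesssim\bar n$, which gives the compactness.

Fix $\eta>0$ and a bounded range of $r$. In Lemma \ref{one}, take $\cZ$ within $\eta$ of $\partial_pW_p|_{p=(1,0)}$ in $L^2$. This changes neither the limit $\Lambda$ nor the bound $\|\partial_tv\|_{L^2}\lesssim\bar n$. It changes $p$ by $O_\eta(\lambda\bar n)$, and it gives
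\[
\Gamma\dot p=\langle\partial_tv,Z\rangle+O(\eta\bar n).
\]
Let $R=\bar\lambda\bar n^{-5/6}$. Choose a radial cut-off $0\le\varphi\le1$, centered at $\by$, equal to $1$ up to radius $R$ and to $0$ beyond radius $Re^{1/\eta}$, such that $|x-\by|^j|\nabla^j\varphi|\lesssim\eta$ for $1\le j\le3$. Put
\[
\mathbf b=\varphi\,(x-\by),\qquad\mathcal Mv=\mathbf b\cdot\nabla v+\tfrac3{10}(\operatorname{div}\mathbf b)v,\qquad\mathcal V=\langle\partial_tv,\mathcal Mv\rangle.
\]
Since $R\bar n=o(\bar\lambda)$, we have $\mathcal Mv=-\lambda\partial_\lambda W_p+o(\bar\lambda)$ in $L^2$. So, with $\Gamma_0=\|\partial_\lambda W_p\|_{L^2}^2$,
\[
\mathcal V=-\Gamma_0\lambda\dot\lambda+O(\eta\bar\lambda\bar n).
\]

The nonlinear term cancels in $\dot{\mathcal V}$. The energy of $v$ beyond radius $R$ is $O(\bar n^2)$, because $(\bar\lambda/R)^3=\bar n^{5/2}$. Therefore
\[
\dot{\mathcal V}=-\int\varphi(\partial_tv)^2-\dot\by\cdot\int\varphi\,\partial_tv\nabla v+\langle\chi f'(v)S+G',\mathcal Mv\rangle+O(\eta\bar n^2).
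\]
Up to $O(\eta\bar n^2)$, the second term is the squared norm of the projection of $\varphi\partial_tv$ on the span of $\nabla W_p$. So the sum of the first two terms is at most $C\eta\bar n^2$.

By \eqref{eqv}, the time integral of the term with $G'$ is $o(\bar\lambda\bar n)$. We also have $\|g\|_{L^{8/3}(\cC(2))}\lesssim T^{3/8}\bar n=o(\bar\lambda^{3/8})$. With \eqref{field} and Lemma \ref{reg}, this gives
\[
\chi f'(v)S=\Phi_kt^{-3}V+o(\bar\lambda^{\frac12}T^{-3})\quad\text{in }L^2.
\]
We conclude that $\dot{\mathcal V}\le-\Gamma_0\kappa\Phi_kt^{-3}\lambda^{3/2}$, up to an error whose time integral is $O(\eta\bar\lambda\bar n)$. Rescale, pass to the limit, and let $\eta\to0$.
\end{proof}

\subsection{Classification proof}
The function $y=\Lambda^2$ of Lemma \ref{convex} is convex and bounded, hence nonincreasing. On an interval $[0,r_1]$ where $y''\ge cy^{3/4}$, it satisfies
\[
y(r)\ge\tfrac12ch^2y(r+h)^{\frac34}.
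\]
So $y$ is halved after a time $Cy(r)^{1/8}$. It therefore vanishes from the time $C'y(0)^{1/8}$ on, provided that this time is at most $r_1$.

First take the $\sigma_i$ equal to a fixed constant. We find $\eta>0$ with the following property. If $T$ is large and $T^2\lambda_k(T)\le\eta$, then
\[
\sup_{[T,2T]}\lambda_k\le\lambda_k(T)+o(T^{-2}),\qquad\lambda_k(2T)=o(T^{-2}).
\]
For $k\in\cB$, there are arbitrarily large such $T$. By iteration, $t^2\lambda_k\to0$. Together with \eqref{am}, this gives $\sigma(T)\to0$.

Next take $\sigma_*=0$. Then $\Lambda(r_2)=0$ for a fixed $r_2$. Arguing by contradiction, and using \eqref{am} again, we obtain the following statement for $T$ large and $\sigma\ge\sigma(T)$ small:
\[
t^2\lambda_k(t)+(t^3|a_k^-(t)|)^{\frac43}\le\frac\sigma2\qquad\text{at }t=T(1+r_2\sigma^{\frac14}),\quad k\in\cB.
\]
Since $\sigma(\cdot)$ is nonincreasing, the same holds with $T$ replaced by any later time. Hence
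\[
\sigma\big(T(1+r_2\sigma^{\frac14})\big)\le\frac\sigma2.
\]
By iteration, $\sigma(\cdot)$ vanishes at the finite time $T\prod_{i\ge0}(1+r_2(2^{-i}\sigma)^{1/4})$. This contradicts $\lambda_k>0$. Therefore $\cB=\emptyset$, and Theorem \ref{th2} is proved.\qed

\end{document}
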